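\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\gM}{\mathfrak{M}}
\newcommand{\gL}{\mathfrak{L}}
\newcommand{\rbar}{\bar r}
\newcommand{\ebar}{\bar\varepsilon}
\newcommand{\red}{\mathrm{red}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
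\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{para}[thm]{}

\begin{document}
\title{Branches of Breuil--M\'ezard cycles in dimension two.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p>2$ and let $K/\Qp$ be any finite extension. We determine the irreducible components of the two-dimensional crystalline lifting rings of $G_K$ in every non-Steinberg Serre weight: at most one is non-ordinary, and each has irreducible, generically reduced special fibre. It follows that every formal branch of a Breuil--M\'ezard cycle is the special fibre of a single component in characteristic zero. This answers a question of Bao, Bergdall and Levin in dimension two. We apply it to count the automorphic forms on a given component of a local lifting ring.
\end{abstract}
\maketitle

\section*{Overview.}

The Breuil--M\'ezard conjecture describes the special fibre of a potentially semistable lifting ring as a whole. Such a ring can have many irreducible components, and the conjecture does not describe them individually.

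For two-dimensional representations of $G_{\Qp}$, Bao, Bergdall and Levin \cite{BBL} recently gave an exact formula for the number of eigenforms on each component, in terms of finitely many counts in small weight. Their formula rests on a local fact: each prime cycle in the support of a Breuil--M\'ezard cycle is a linear combination of special fibres of components in characteristic zero. They leave open whether this persists beyond $\GL_2(\Qp)$, and identify the formal branching of these cycles as what must be understood in order to generalise the formula \cite[\S1.2, Remark 1.5.1]{BBL}.

We settle this question for two-dimensional representations of every $p$-adic field, $p>2$, with no hypothesis on the ramification or on the residual representation. The main step is a connectedness theorem for Kisin varieties. We do not treat dimensions greater than two, where the question remains open.

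\section{Introduction.}

Fix a prime $p>2$ and an extension $K/\Qp$ of degree $d=ef$, with ramification index $e$ and residue field $k$. Let $E$ be a sufficiently large coefficient field, with integers $\cO$, uniformiser $\varpi$ and residue field $\F$. Let $\rbar:G_K\to\GL_2(\F)$ be continuous, with universal lifting ring $R^\square$.

By a \emph{component} we mean an irreducible component $Z$ of a potentially semistable lifting ring of $\rbar$ of regular Hodge type. Its special fibre $\overline Z$ defines a cycle $[\overline Z]$ of dimension $d+4$ on $\Spec R^\square/\varpi$. A \emph{branch} is an irreducible component of some $\overline Z$. The branches are the formal branches at $\rbar$ of the reduced Emerton--Gee stack.

Write a Serre weight as
\[
\sigma=\bigotimes_{i\in\Z/f}(\det{}^{b_i}\otimes\Sym^{h_i-1}k^2)\otimes_{k,\kappa_i}\F,\qquad 1\le h_i\le p,
\]
where the $\kappa_i$ are the embeddings of $k$ in $\F$. It is \emph{Steinberg} if all $h_i=p$. Fix one such expression for each $\sigma$, and fix lifts $\tilde\kappa_i:K\to E$ of the $\kappa_i$. Let $R^\sigma$ (respectively $R^{\sigma,\st}$) be the crystalline (respectively semistable) lifting ring of $\rbar$ with Hodge--Tate weights $\{b_i,b_i+h_i\}$ at $\tilde\kappa_i$ and $\{0,1\}$ at the other embeddings.

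Such a lift is \emph{ordinary} if it has a crystalline subcharacter with the smaller weight at every embedding. Let $\Xi_\sigma$ be the set of subcharacters of $\rbar$ which are reductions of crystalline characters with these smaller weights. It has at most two elements.

\begin{ithm}\label{A}
Suppose that $\sigma$ is not Steinberg and that $R^\sigma\ne0$.
\begin{enumerate}
\item For each $\chi\in\Xi_\sigma$, the ordinary points whose subcharacter lifts $\chi$ make up one irreducible component of $\Spec R^\sigma[1/p]$. The non-ordinary points, if there are any, make up one further irreducible component.
\item Every irreducible component of $\Spec R^\sigma$ has irreducible and generically reduced special fibre.
\end{enumerate}
\end{ithm}

Call a component \emph{basic} if it is a component of $\Spec R^\sigma$ with $\sigma$ not Steinberg, or of $\Spec R^{\sigma,\st}$ with $\sigma$ one-dimensional. All basic components are crystalline, unless $\rbar$ is a twist of an extension of $\ebar^{-1}$ by $1$.

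\begin{ithm}\label{B}
If $Y$ is basic then $[\overline Y]$ is a prime cycle, and $Y\mapsto\overline Y_{\red}$ is a bijection from the basic components to the branches. Thus for every component $Z$ there are unique integers $m_Y(Z)\ge0$ with
\[
[\overline Z]=\sum_{Y\text{ basic}}m_Y(Z)\,[\overline Y].
\]
\end{ithm}

So no linear combinations are needed in the question of \cite{BBL}: each branch lifts on its own. The $[\overline Y]$ cannot be replaced here by the Breuil--M\'ezard cycles; see Remark~\ref{three}.

For the global application, take a mod $p$ representation which is automorphic for a definite unitary group of rank two and satisfies the Taylor--Wiles hypotheses of \ref{global}. Given potentially crystalline components $Z=(Z_v)_{v|p}$ of its local lifting rings, let $N(Z)$ be the number of automorphic lifts which are unramified away from $p$ and lie on every $Z_v$.

\begin{ithm}\label{C}
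There are integers $n(Y)\ge0$, indexed by the tuples $Y=(Y_v)_{v|p}$ of basic components, such that
\[
N(Z)=\sum_Y\Big(\prod_{v|p}m_{Y_v}(Z_v)\Big)\,n(Y)
\]
whenever all the $Z_v$ are potentially Barsotti--Tate, and also whenever $N(Z)\ne0$. If every $Y_v$ is crystalline, then $n(Y)=N(Y)>0$.
\end{ithm}

When $\sigma$ is one-dimensional, Theorem~\ref{A}(1) is the description of Barsotti--Tate lifting rings due to Kisin \cite{KisFF}, Gee \cite{Gee} and Imai \cite{Imai}; see also Hellmann \cite{Hel}. In the Fontaine--Laffaille range $R^\sigma$ is formally smooth. For general $\sigma$, Gee, Liu and Savitt \cite{GLS} determined when $R^\sigma\ne0$. Bartlett \cite{Bar1,Bar2} constructed smooth resolutions of such rings, under a hypothesis on $\rbar$, and used them to prove potential diagonalisability. The resolution in \S\ref{resolution} is a characteristic $p$ version of the constructions of Kisin and Bartlett. What we add is the connectedness of its non-ordinary fibres, for all $\sigma$, $K$ and $\rbar$.

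The proof of Theorem~\ref{A} is a count. In \S2 we construct the ordinary components, each of which accounts for one branch. In \S3 we show that the Kisin variety has at most one connected component beyond the ordinary ones. Following Hellmann, we stratify it by affine spaces. Each connected component then contains a stratum which is a point, and we show that only one non-ordinary stratum can be a point. For reducible $\rbar$ the argument is related to the comparison of extensions of rank one modules in \cite[\S5]{GLS}. In \S4 we show that the connected components of the Kisin variety bound the number of irreducible components of $R^\sigma/\varpi$, and that this ring is generically reduced. This leaves room for only one non-ordinary component, with one branch. In \S5 we deduce Theorem~\ref{C}, using the patched modules of Gee and Kisin \cite{GK} and the degree argument of \cite{BBL}.

\subsection{Notation}
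The cyclotomic character $\varepsilon$ has Hodge--Tate weight $-1$, and all functors of $p$-adic Hodge theory are covariant. Potentially Barsotti--Tate means potentially crystalline with all weights $\{0,1\}$; the corresponding ring of inertial type $\tau$ is $R^{0,\tau}$. We number the embeddings so that $\kappa_i^p=\kappa_{i-1}$. Fix a uniformiser $\pi$ of $K$ and a compatible system of $p$-power roots of it, generating $K_\infty$. We enlarge $E$ freely. Our results hold for all large $E$, so the irreducibility statements are geometric. Components carry their reduced structure.

\section{Crystalline lifting rings.}

\subsection{The Emerton--Gee stack}

\begin{para}\label{facts}
By \cite{KisPst}, a nonzero potentially crystalline or potentially semistable lifting ring $R$ of regular Hodge type is reduced, $\cO$-flat and equidimensional of dimension $d+5$. In the potentially crystalline case $R[1/p]$ is regular. Let $\cX$ be the stack of rank two \'etale $(\varphi,\Gamma)$-modules for $K$. We use the following results.

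(a) \cite[\S4.8]{EG} The condition defining $R$ cuts out a closed substack of $\cX$, whose pullback along the versal morphism $\Spf R^\square\to\cX$ is $\Spf R$. Its special fibre is an algebraic stack of finite type over $\F$, and receives a versal morphism from $\Spec R/\varpi$. Such a morphism is flat with geometrically regular fibres.

(b) \cite[\S\S5.5, 6.5, 8.6]{EG}, \cite{CEGS} The irreducible components $\cX_\sigma$ of $\cX_{\red}$ are in bijection with the Serre weights. If $\sigma$ is not Steinberg, the $\Fb$-points of $\cX_\sigma$ are the $\rbar$ with $R^\sigma\neq0$. Those in a dense open substack are non-split extensions of characters $\chi_2$ by $\chi_1$ with $\chi_1\chi_2^{-1}\ne1,\ebar$. If $\sigma$ is Steinberg, twists of extensions of $\ebar^{-1}$ by $1$ are dense in $\cX_\sigma$.

(c) \cite[Theorem A]{GK}, \cite{GLS} If $R^\sigma\ne0$, and $\sigma$ is a constituent of the reduction of the $\GL_2(\cO_K)$-type $\sigma(\tau)$, then $R^{0,\tau}\ne0$.
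\end{para}

\begin{lem}\label{restrict}
Let $\sigma$ be non-Steinberg, and put $\overline R=(R^\sigma/\varpi)_{\red}$.
\begin{enumerate}
\item $\overline R$ is a quotient of $R^{0,\tau}$, for a tame type $\tau$ such that the reduction of $\sigma(\tau)$ has no Steinberg constituent.
\item Let $V_1,V_2$ be finite $\F[G_K]$-modules, each of which is either unramified or given by a point of $\overline R$ in a finite local $\F$-algebra. Then every $G_{K_\infty}$-equivariant linear map $V_1\to V_2$ is $G_K$-equivariant.
\end{enumerate}
\end{lem}
\begin{proof}
The weight $\sigma$ is a constituent of the reduction of a character or of an irreducible principal series of $\GL_2(k)$. Take this for $\sigma(\tau)$; its reduction has no Steinberg constituent. By (b) and (c), the reduced stack $\cX_\sigma$ is contained in the potentially Barsotti--Tate stack of type $\tau$. Now (a) gives (1).

The type $\tau$ becomes trivial over $K'=K(\pi')$, where $\pi'^{\,p^f-1}=\pi$. So the duals of the $V_j|_{G_{K'}}$ come from finite flat group schemes. The field $K'K_\infty$ is generated over $K'$ by a compatible system of $p$-power roots of $\pi'$. Restriction from finite flat representations of $G_{K'}$ to $G_{K'K_\infty}$ is therefore fully faithful \cite[Theorem 3.4.3]{Bre}. Since $G_{K'}$ and $G_{K_\infty}$ generate $G_K$, we obtain (2). (Compare \cite{CEGS}.)
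\end{proof}

\subsection{Ordinary components}
The constructions here are standard; cf.\ \cite[\S2.4]{Kis2}. When working with a single $\sigma$, we twist by a crystalline character and \emph{assume that all $b_i=0$}. Then a lift is ordinary if and only if it has an unramified subcharacter, and $\Xi_\sigma$ is the set of unramified subcharacters of $\rbar$.

\begin{prop}\label{ordinary}
Suppose that $\sigma$ is not Steinberg, $R^\sigma\ne0$ and $\chi\in\Xi_\sigma$. There is an irreducible component $Z_\chi$ of $\Spec R^\sigma$ whose $\Qpbar$-points are the ordinary points with subcharacter lifting $\chi$. Its special fibre is irreducible. If $\rbar/\chi\not\cong\chi$, then $Z_\chi$ is formally smooth over $\cO$.
\end{prop}
\begin{proof}
Let $\psi$ be the common restriction to inertia of the determinants of the points of $R^\sigma$. Let $P\subset\mathbb P^1_{R^\square}$ be the closed subscheme of stable lines on which $G_K$ acts by an unramified lift of $\chi$, with inertia acting on the quotient by $\psi$. Its closed fibre is a point or $\mathbb P^1$.

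Put $\theta=\chi^2(\det\rbar)^{-1}$, and suppose first that $\theta\ne\ebar$. Then $H^2(G_K,\theta)=0$, so the cocycles valued in any deformation of $\theta$ form a free module of rank $d+1$, compatibly with base change. A deformation of a closed point of $P$ consists of a line, two unramified twists and a cocycle. Hence the completed local rings of $P$ at closed points are formally smooth over $\cO$ of relative dimension $d+4$. The $\Qpbar$-points of $P$ are crystalline, because $H^1_f=H^1$ for a crystalline character other than $\varepsilon$ with negative weights.

If $\theta=\ebar$, comparing the restrictions to inertia shows that all $h_i=1$. In this case we also require in the definition of $P$ that the extension be peu ramifi\'ee. This holds for $\rbar$, as its dual is finite flat. The peu ramifi\'ee cocycles again form a free module of rank $d+1$, compatibly with base change, and give exactly the crystalline extensions \cite[\S2.4]{Kis2}. So the same conclusions hold.

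Thus $P$ and its special fibre are regular and connected, hence irreducible. The map $P\to\Spec R^\square$ is proper, factors through $\Spec R^\sigma$, and is injective on $\Qpbar$-points. Its image $Z_\chi$ therefore has dimension $d+5$ and irreducible special fibre. If $\rbar/\chi\not\cong\chi$, the line lifts in at most one way, so $P\cong Z_\chi$.
\end{proof}

\begin{prop}\label{semistable}
Let $\sigma$ be trivial. The irreducible components of $\Spec R^{\sigma,\st}$ are those of $\Spec R^\sigma$, together with one component $Z_\chi^{\st}$ for each unramified $\chi\subset\rbar$ with $\rbar/\chi\cong\chi\ebar^{-1}$. The special fibre of $Z^{\st}_\chi$ is irreducible and generically reduced. Its support determines $\chi$, and is not contained in $\Spec R^{\sigma'}$ for any non-Steinberg $\sigma'$.
\end{prop}
\begin{proof}
A non-crystalline point of $R^{\sigma,\st}$ is an unramified twist of an extension of $\varepsilon^{-1}$ by $1$, and every such twist is semistable. Given $\chi$, let $\mu$ be the square root of $\varepsilon\det r^{\mathrm{univ}}$ which lifts $\chi$. Let $P\subset\mathbb P^1_{R^\square}$ be the locus where $\mu$ is unramified and $G_K$ acts on the line by $\mu$. As $H^2(G_K,\cO(1))$ is free, the cocycles valued in $\varepsilon$ form a free module of rank $d+2$, compatibly with base change. Arguing as before, the image $Z_\chi^{\st}$ of $P$ is a component with irreducible special fibre. These components contain all the non-crystalline points.

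Let $c_0$ be a cocycle defining $\rbar$, and let $c_\pi$ be the Kummer cocycle of $\pi^{1/p}$. Then $c_0+tc_\pi$ defines an $\F[[t]]$-point of $Z^{\st}_\chi$. It is non-split over $\F((t))$, so it determines $\chi$. Modulo $t^2$ it is constant on $G_{K_\infty}$ but not on $G_K$. By Lemma~\ref{restrict}(2), it is not a point of any $R^{\sigma'}$ with $\sigma'$ non-Steinberg.

In particular, at the generic point of the special fibre of $Z^{\st}_\chi$, some $r^{\mathrm{univ}}(g)-\mu(g)$ is nonzero. The line must be its kernel. So $P\to Z^{\st}_\chi$ is an isomorphism near this point, which gives generic reducedness.
\end{proof}

\section{Kisin varieties.}

\subsection{Lattices of weight $h$}
Put $H_i=h_i+e-1$. The \'etale $\varphi$-module of $\rbar|_{G_{K_\infty}}$, with scalars extended to $\Fb$, is a family $M=(M_i)_{i\in\Z/f}$ of two-dimensional $\Fb((u))$-vector spaces. It has $\Fb$-linear maps $\varphi:M_{i-1}\to M_i$, semilinear for $u\mapsto u^p$.

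\begin{defn}\label{weight}
A family of $\Fb[[u]]$-lattices $\gM_i\subset M_i$ has \emph{weight $h$ at $i$} if $\varphi(\gM_{i-1})$ spans a sublattice of $\gM_i$ of colength $H_i$, and the linear map
\[
\varphi:\gM_{i-1}/u\gM_{i-1}\longrightarrow\gM_i/u^{h_i}\gM_i
\]
is not injective. (This map is defined because $h_i\le p$.) We let $\cK$ be the reduced projective variety of families which have weight $h$ at every $i$.
\end{defn}

\begin{thm}\label{connected}
Let $n$ be the number of distinct unramified subcharacters of $\rbar|_{G_{K_\infty}}$. Then $\cK$ has at most $n+1$ connected components.
\end{thm}

We will partition $\cK$ into finitely many strata isomorphic to affine spaces, in such a way that each connected component contains a closed stratum. A closed stratum is projective, so it is a point. We call a stratum \emph{rigid} if it is a point.

\begin{para}
Say that an integer $s$ is \emph{admissible at $i$} if it lies in one of the two ranges below, and set
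\[
\Lambda_i(s)=\begin{cases}\Fb[[u]]&\text{if }0\le s\le e-1,\\
\Fb u^{H_i-s}+u^{h_i}\Fb[[u]]&\text{if }\max(e,h_i)\le s\le H_i.\end{cases}
\]
Put $g_i=h_i-e+1$. For admissible $s>0$, let $t_i(s)=g_i$ if $s=h_i\ge e$, and let $t_i(s)=1$ otherwise. Then
\begin{equation}\label{start}
t_i(s)\ge1,\qquad u^{s-t_i(s)}\in\Lambda_i(s).
\end{equation}
\end{para}

\begin{lem}\label{triangular}
Suppose that $\gM_{i-1}$ and $\gM_i$ have bases in which
\[
\varphi(v_{i-1})=cu^{H_i-s}v_i,\qquad \varphi(w_{i-1})=zv_i+c'u^sw_i,
\]
with $c,c'\in\Fb^\times$. Then the family has weight $h$ at $i$ if and only if $s$ is admissible and $z\in\Lambda_i(s)$.
\end{lem}
\begin{proof}
Integrality means that $0\le s\le H_i$ and $z\in\Fb[[u]]$. If $s\le e-1$, then $v_{i-1}$ lies in the kernel in Definition~\ref{weight}. If $s\ge e$ it does not, and the kernel is nonzero exactly when it contains $w_{i-1}+xv_{i-1}$ for some $x\in\Fb$. This says that $s\ge h_i$ and $z\equiv-xcu^{H_i-s}\pmod{u^{h_i}}$.
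\end{proof}

\subsection{The reducible case}

\begin{para}
Suppose that $\rbar$ is reducible, and fix a rank one $\varphi$-submodule $N\subset M$. Choose bases $x_i$ of $N_i$ and $y_i$ of $M_i/N_i$ with
\[
\varphi(x_{i-1})=c_iu^{m_i}x_i,\qquad\varphi(y_{i-1})=c'_iu^{m'_i}y_i,\qquad c_i,c_i'\in\Fb^\times.
\]
A point of $\cK$ has bases $v_i,w_i$, where $v_i=u^{a_i}x_i$ and $w_i$ lifts some $u^{a'_i}y_i$. These are as in Lemma~\ref{triangular}, for admissible integers $s_i$ satisfying
\begin{equation}\label{sa}
H_i-s_i=m_i+pa_{i-1}-a_i,\qquad s_i=m'_i+pa'_{i-1}-a'_i.
\end{equation}
Each of the tuples $s$, $a$, $a'$ determines the other two. Let $\cK_s$ be the stratum with given $s$.

Fix a point of $\cK_s$. The others are obtained by replacing $w_i$ with $w_i+\xi_iv_i$, where $\xi_i\in\Fb((u))/\Fb[[u]]$. By Lemma~\ref{triangular}, the conditions on $\xi$ are
\begin{equation}\label{linear}
c_iu^{H_i-s_i}\varphi(\xi_{i-1})-c'_iu^{s_i}\xi_i\in\Lambda_i(s_i).
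\end{equation}
These are linear, so $\cK_s$ is an affine space. The conditions $u^{a_i}x_i\in\gM_i$ are closed. So within any connected component, a stratum with $a$ minimal is closed.
\end{para}

\begin{lem}\label{redrigid}
At most one stratum $\cK_s$ with $s\ne0,H$ is rigid.
\end{lem}
\begin{proof}
Let $\cK_s$ be rigid, with $s\ne0$. Define integers $t_i$ by
\[
t_i=t_i(s_i)\ \text{ if }s_i>0,\qquad t_i=pt_{i-1}-H_i\ \text{ if }s_i=0.
\]
We claim that $H_i-s_i<pt_{i-1}$ for every $i$.

If not, there are integers $l<j\le l+f$ such that $s_l>0$, the claim fails at $j$, and for $l<i<j$ the claim holds and $s_i=0$. Then $t_l,\dots,t_{j-1}\ge1$. Put
\[
\xi_l=u^{-t_l},\qquad \xi_i=(c_i/c'_i)u^{H_i}\varphi(\xi_{i-1})\quad(l<i<j),
\]
and put $\xi_i=0$ in the remaining classes modulo $f$. Thus $\xi_i$ has order $-t_i$ for $l\le i<j$. The left side of \eqref{linear} vanishes for $l<i<j$. Its second term at $l$ lies in $\Lambda_l(s_l)$ by \eqref{start}. At $j$ we have $H_j-s_j\ge pt_{j-1}\ge h_j$, so $\Lambda_j(s_j)=\Fb[[u]]$, and this contains the first term. All other terms are zero. So $\xi$ is a nonzero solution, contrary to rigidity.

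The claim shows that all $t_i\ge1$, and that
\begin{equation}\label{tineq}
t_i\le pt_{i-1}-(H_i-s_i).
\end{equation}
Indeed, this is an equality if $s_i=0$, and it is the claim if $t_i=1$. In the remaining case $H_i-s_i=e-1$ and $t_i=h_i-e+1$, and we use $h_i\le p$.

Now let $\cK_{\tilde s}$ be a nonempty stratum with $\tilde s\ne H$, and put $\delta=a-\tilde a$. By \eqref{sa},
\begin{equation}\label{delta}
\delta_i=p\delta_{i-1}+s_i-\tilde s_i.
\end{equation}
Subtracting \eqref{tineq} gives
\[
\delta_i-t_i\ge p(\delta_{i-1}-t_{i-1})+(H_i-\tilde s_i).
\]
The last terms are non-negative and not all zero. Iterating $f$ times gives $\delta_i-t_i>p^f(\delta_i-t_i)$. Hence $\delta_i<t_i$ for all $i$.

We deduce that $\delta_i\le0$ whenever $s_i>0$. This is clear if $t_i=1$. Otherwise $s_i=h_i$, and $\delta_i\ge1$ would give $e\le h_i-\delta_i\le h_i-1$. Then $\tilde s_i=h_i-\delta_i+p\delta_{i-1}$ is negative if $\delta_{i-1}<0$, lies in $[e,h_i-1]$ if $\delta_{i-1}=0$, and exceeds $H_i$ if $\delta_{i-1}>0$. None of these values is admissible.

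If $s_i=0$, then $\delta_i\le p\delta_{i-1}$ by \eqref{delta}. So by induction $\delta_i\le0$ for all $i$. If both strata are rigid and $s,\tilde s\ne0,H$, symmetry gives $\delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{connected} for reducible $\rbar$]
By Lemma~\ref{redrigid}, at most one connected component is disjoint from $\cK_0\cup\cK_H$. It remains to see that at most $n$ components meet this set.

If $\cK_H$ is nonempty, then $N$ corresponds to an unramified subcharacter. Given a point of $\cK_0$, we can solve the equations
\[
z_i+c_iu^{H_i}\varphi(\xi_{i-1})=c'_i\xi_i
\]
in $\Fb[[u]]$ by successive approximation. So we may assume that $\varphi(w_{i-1})=c'_iw_i$. The $w_i$ then span a complement $N'$ to $N$, which again corresponds to an unramified subcharacter.

This proves the bound, unless both strata are nonempty and $N\cong N'$. In that case the connected group $\operatorname{Aut}(M)=\GL_2$ acts on $\cK$. An element carrying $N'$ to $N$ moves our point into $\cK_H$, so the two strata lie in the same component.
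\end{proof}

\subsection{The irreducible case}

\begin{para}
Suppose that $\rbar$ is irreducible. It is then induced from the unramified quadratic extension of $K$, and remains irreducible on $G_{K_\infty}$. So there are vectors $x_j$, $j\in\Z/2f$, such that $x_i,x_{i+f}$ is a basis of $M_i$ and $\varphi(x_{j-1})\in\Fb^\times u^{m_j}x_j$. Call the vectors $u^mx_j$ \emph{monomials}.

There are unique real numbers $\nu_j$ with $\nu_j+m_j=p\nu_{j-1}$. Put $\nu(u^mx_j)=m+\nu_j$, and extend $\nu$ to each $M_i$ by taking the minimum over the monomials occurring in a vector. Then $\nu\circ\varphi=p\nu$. Moreover $\nu_j-\nu_{j+f}\notin\Z$. For otherwise we could rescale the $x_j$ to have $m_j=m_{j+f}$ for all $j$; then $\varphi^f$ would act by a power of $u$ times a constant matrix, and $M$ would be reducible.

It follows that the values of $\nu$ on a lattice $\gM_i$ form two progressions $\alpha_i+\Z_{\ge0}$ and $\beta_i+\Z_{\ge0}$, where $\eta_i:=\alpha_i-\beta_i$ is positive and not an integer. Let $v_i$ and $w_i^0$ be the monomials of values $\alpha_i$ and $\beta_i$. The lattices with these invariants form an Iwahori orbit. They are the lattices with basis
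\begin{equation}\label{cell}
v_i,\quad w_i=w^0_i+\xi_iv_i,\qquad \ord_u\xi_i>-\eta_i,
\end{equation}
with $\xi_i$ taken modulo $\Fb[[u]]$.

The colength conditions say that $\alpha_i+\beta_i+H_i=p(\alpha_{i-1}+\beta_{i-1})$, so $\alpha_i+\beta_i$ is constant on $\cK$. Hence $\eta_i=|\theta_i+2m|$, for a fixed $\theta_i\notin\Z$ and an integer $m$ which determines $(\alpha_i,\beta_i)$. Different $m$ give different values $|\theta_i+2m|$. Exactly one of these, say $\eta_i^0$, is less than $1$, and any two of them have sum at least $2$.

Let $\cK_\eta$ be the stratum with given $\eta=(\eta_i)$. The conditions $\nu(\gM_i)\ge\beta_i$ are closed. So once we know that the strata are affine spaces, each connected component will contain a closed stratum, namely one with $\beta$ maximal.
\end{para}

\begin{para}\label{cases}
Fix a nonempty stratum $\cK_\eta$. Call $i$ \emph{straight} if $\varphi(v_{i-1})$ is a multiple of $v_i$, and \emph{crossed} otherwise. Some index is crossed, since $\varphi^f$ interchanges the two coordinate axes.

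If $i$ is straight, Lemma~\ref{triangular} applies. The condition at $i$ is \eqref{linear}, for suitable constants $c_i,c'_i$ and an admissible $s_i$ with
\begin{equation}\label{straight}
\eta_i-p\eta_{i-1}=2s_i-H_i.
\end{equation}

If $i$ is crossed, write $\varphi(v_{i-1})=cu^aw_i^0$ and $\varphi(w^0_{i-1})=c'u^bv_i$. Then
\begin{equation}\label{crossed}
a+b=H_i,\qquad a-b=\eta_i+p\eta_{i-1},
\end{equation}
and the matrix of $\varphi$ in the bases \eqref{cell} is
\[
\begin{pmatrix}-cu^a\xi_i&c'u^b-cu^a\varphi(\xi_{i-1})\xi_i\\ cu^a&cu^a\varphi(\xi_{i-1})\end{pmatrix}.
\]
By \eqref{cell} and \eqref{crossed}, the upper right entry has order $b$ and the others have larger order. So the matrix is integral if and only if $b\ge0$. Moreover, if some nonzero constant combination of the columns is divisible by $u^{h_i}$, then so is the first column. The condition at $i$ is therefore
\begin{equation}\label{crossedcond}
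b\ge0,\qquad a\ge h_i,\qquad u^{a-h_i}\xi_i\in\Fb[[u]].
\end{equation}
Note that it does not involve $\xi_{i-1}$. All the conditions on $\xi$ are linear, so $\cK_\eta$ is an affine space.
\end{para}

\begin{lem}\label{recursion}
If $\cK_\eta$ is rigid, then for every $i$ we have
\[
\eta_i=\max\{\eta_i^0,\ p\eta_{i-1}-H_i,\ g_i-p\eta_{i-1}\}.
\]
\end{lem}
\begin{proof}
The inequality $\ge$ holds on every nonempty stratum. At a straight index it follows from \eqref{straight}, because admissibility gives $g_i\le|2s_i-H_i|\le H_i$. At a crossed index, \eqref{crossed} and \eqref{crossedcond} give $g_i\le\eta_i+p\eta_{i-1}\le H_i$.

Suppose that the inequality is strict at $l$, so that in particular $\eta_l>1$. If $l$ is straight, then $s_l>0$, and we put $\xi_l=u^{-t_l(s_l)}$. This satisfies \eqref{cell}: either $t_l(s_l)=1$, or $t_l(s_l)=g_l=\eta_l-p\eta_{l-1}$. If $l$ is crossed, then $a-b>g_l$, so $a>h_l$, and we put $\xi_l=u^{-1}$.

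Let $j\le l+f$ be the first crossed index after $l$. Put
\[
\xi_i=(c_i/c'_i)u^{H_i-2s_i}\varphi(\xi_{i-1})\qquad(l<i<j),
\]
and put $\xi_i=0$ in the remaining classes. By \eqref{straight}, the bound in \eqref{cell} holds for every $i$. The condition at $l$ holds by \eqref{start} or \eqref{crossedcond}. The left side of \eqref{linear} vanishes for $l<i<j$, and the condition at $j$ does not involve $\xi_{j-1}$. So $\xi$ is a nonzero solution, contrary to rigidity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{connected} for irreducible $\rbar$]
Suppose that $\cK_\eta$ and $\cK_{\tilde\eta}$ are distinct rigid strata. By Lemma~\ref{recursion}, $\eta_i\ne\tilde\eta_i$ for every $i$, so that $\eta_i+\tilde\eta_i\ge2$.

Say that $\eta_{i-1}>\tilde\eta_{i-1}$. Since $H_i+g_i=2h_i\le2p$, we have
\[
p\eta_{i-1}-H_i\ge\max\{p\tilde\eta_{i-1}-H_i,\ g_i-p\tilde\eta_{i-1}\}.
\]
The lemma now gives $\eta_i>\tilde\eta_i$. By induction this holds for all $i$, so all $\eta_i>1$. As $g_i\le p$, the lemma then gives $\eta_i=p\eta_{i-1}-H_i$ for all $i$. This is impossible at a crossed index, where $\eta_i+p\eta_{i-1}\le H_i$. So there is at most one rigid stratum, and hence at most one connected component.
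\end{proof}

\section{Special fibres.}

\subsection{A resolution in characteristic $p$}\label{resolution}
In this subsection $\sigma$ is non-Steinberg, with all $b_i=0$, and $R^\sigma\ne0$. We write $\overline R=(R^\sigma/\varpi)_{\red}$.

\begin{para}\label{gls}
Let $r$ be a $\Qpbar$-point of $R^\sigma$, with Breuil--Kisin module $\gM(r)$. By \cite[Theorem 2.4.1]{GLS}, the reduction of $\gM(r)$ has bases in which the $i$th Frobenius matrix is $A_i\operatorname{diag}(1,u^{h_i})$, with $A_i$ integral and $\ord_u\det A_i=e-1$. This reduction is therefore a point of $\cK$.

We also use the isomorphism $(\gM(r)/u)[1/p]\cong D_{\mathrm{cris}}(r)$ of \cite{KisF}. If the trace of $\varphi^f$ on $\gM(r)_0/u$ is a unit, then $D_{\mathrm{cris}}(r)$ has a subobject of slope zero. Since the weights are non-negative, this subobject is weakly admissible with all weights zero, and so $r$ is ordinary.
\end{para}

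\begin{para}\label{stack}
Let $\cC$ be the stack whose points over an $\F$-algebra $A$ consist of the following data, for $i\in\Z/f$.
\begin{itemize}
\item A projective $A[[u]]$-module $\gM_i$ of rank two, with a line subbundle $\ell_i\subset\gM_i/u$.
\item Lattices $\gL_{i,0}\subset\dots\subset\gL_{i,e-1}$ in $\varphi^*\gM_{i-1}[1/u]$. Here
\[
\gL_{i,0}=\varphi^*\gM_{i-1}+u^{-h_i}A[[u]]\cdot\varphi^*\ell_{i-1},
\]
which makes sense as $h_i\le p$, and each $\gL_{i,j}$ with $j\ge1$ is the preimage of a line subbundle of $u^{-1}\gL_{i,j-1}/\gL_{i,j-1}$.
\item An isomorphism $\gL_{i,e-1}\cong\gM_i$.
\end{itemize}
These data make $(\gM_i)$ a Breuil--Kisin module of height at most $p$, and $\cC$ is projective over the stack of such modules. By \cite[\S2]{PR} and \cite[\S3.1]{EG}, $\cC$ is thus an algebraic stack of finite type, with a projective morphism to the stack $\cR$ of \'etale $\varphi$-modules.

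The stack $\cC$ is smooth and irreducible of dimension $d$. To see this, put $L=\GL_2[[u]]^f$, and let $\widetilde\cC\to\cC$ be the $L$-torsor of bases of the $\gM_i$. Forgetting the isomorphisms makes $\widetilde\cC$ an $L$-torsor over a tower $Q$ of $d$ $\mathbb P^1$-bundles. The two actions of a deep enough congruence subgroup $L'$ have the same orbits \cite[Proposition 2.2]{PR}. So $\widetilde\cC/L'$ is an $L/L'$-torsor over both $\cC$ and $Q$.

The fibre of $\cC\to\cR$ over $M$ maps onto $\cK$, with connected fibres. Indeed, for given lattices, $\ell_{i-1}$ is any line in the kernel in Definition~\ref{weight}, and the chains $\gL_{i,\bullet}$ then form a Springer fibre for $\GL_{e-1}$.

Let $T$ be the function on $\cC$ given by the trace of $\varphi^f$ on $\gM_0/u$. It is nonzero, as the Frobenius matrices $\operatorname{diag}(1,u^{H_i})$ show.
\end{para}

\begin{para}
There is a morphism $\cX\to\cR$ which on Galois representations is restriction to $G_{K_\infty}$ \cite[\S3.7]{EG}. By \ref{facts}(b) and \ref{gls}, the proper morphism $\cC\times_\cR\cX_\sigma\to\cX_\sigma$ is surjective on $\Fb$-points, and hence surjective. Its base change
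\[
W:=\cC\times_\cR\Spec\overline R\longrightarrow\Spec\overline R
\]
is therefore projective and surjective.
\end{para}

\begin{lem}\label{open}
Let $V\subset W$ be an irreducible closed subset whose image is an irreducible component of $\Spec\overline R$. Then $V$ is a connected component of $W$, and $T$ does not vanish identically on $V$.
\end{lem}
\begin{proof}
Let $y\in V$ be a closed point. Consider the deformations of the corresponding object of $\cC$, together with a basis of the associated $G_{K_\infty}$-representation lifting the given one. These have no nontrivial automorphisms, and the bases form a torsor under the formal group of $\GL_2$. Since $\cC$ is smooth of dimension $d$, they are represented by a power series ring $S$ in $d+4$ variables over the residue field of $y$.

By Lemma~\ref{restrict}(2), an Artinian point of $\overline R$ is determined by the restriction of its representation to $G_{K_\infty}$. So $S\to\widehat\cO_{W,y}$ is surjective. On the other hand, the dimension formula gives $\dim\cO_{V,y}\ge d+4$. Hence $S=\widehat\cO_{W,y}=\widehat\cO_{V,y}$.

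Thus $V$ and $W$ agree near every closed point of $V$, so $V$ is open. Finally $T\ne0$ in $S$, because $\cC$ is integral and $\Spec S\to\cC$ is flat.
\end{proof}

\begin{prop}\label{count}
The scheme $\Spec R^\sigma/\varpi$ is generically reduced, and has at most $|\Xi_\sigma|+1$ irreducible components.
\end{prop}
\begin{proof}
Each irreducible component of $\Spec\overline R$ is the image of some $V$ as in Lemma~\ref{open}. So their number is at most the number of connected components of $W$. Every connected component of $W$ meets the closed fibre, so by \ref{stack} this is at most the number of connected components of $\cK$. By Lemma~\ref{restrict}(2), the integer $n$ in Theorem~\ref{connected} is $|\Xi_\sigma|$. This proves the bound.

By the last assertion of Lemma~\ref{open}, the image in $\cX_\sigma$ of the locus $T=0$ is a proper closed subset. Choose an $\Fb$-point $\rbar'$ outside it, and in the open substack of \ref{facts}(b). By \ref{gls}, all crystalline lifts of $\rbar'$ of weight $\sigma$ are ordinary. As $\rbar'$ is a non-split extension of distinct characters, Proposition~\ref{ordinary} shows that its crystalline lifting ring is formally smooth.

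The special fibre of the crystalline stack of weight $\sigma$ is irreducible by \ref{facts}(b), and we have just found a smooth point on it. So it is generically reduced. By \ref{facts}(a), the same is true of its versal ring $R^\sigma/\varpi$ at $\rbar$.
\end{proof}

\subsection{Local results}

\begin{proof}[Proof of Theorem~\ref{A}]
As $R^\sigma$ is reduced, equidimensional and $\cO$-flat, we have
\[
[\Spec R^\sigma/\varpi]=\sum_Z[\overline Z],
\]
where $Z$ runs over its irreducible components. By Proposition~\ref{count}, the left side is a sum of at most $|\Xi_\sigma|+1$ distinct prime cycles. So every $\overline Z$ is generically reduced, and no two of them share a branch.

By Proposition~\ref{ordinary}, the components $Z_\chi$ account for exactly $|\Xi_\sigma|$ of these prime cycles. Hence there is at most one other component, and its special fibre is irreducible. Its points in characteristic zero are precisely the non-ordinary ones, since the components of the regular scheme $\Spec R^\sigma[1/p]$ are disjoint.
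\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The cycles $[\overline Y]$ are prime by Theorem~\ref{A} and Proposition~\ref{semistable}.

They are also distinct. For two components of the same $R^\sigma$, we have just seen this. The special fibre of a component of $R^\sigma$ dominates $\cX_\sigma$, by flatness, and so determines $\sigma$. The non-crystalline basic components are covered by Proposition~\ref{semistable} and its twists.

By \ref{facts}(b) and Proposition~\ref{semistable}, $\cX_{\red}$ is covered by the crystalline stacks of non-Steinberg weight and the semistable stacks of one-dimensional weight. Any branch $B$ therefore maps into one of these finitely many closed substacks. By \ref{facts}(a), $B\subset\overline Y$ for some basic $Y$. Both have dimension $d+4$, so $B=\overline Y_{\red}$.
\end{proof}

\begin{rem}\label{three}
Three components can occur in Theorem~\ref{A}. Take $f=1$, $e=p$ and $\sigma=\Sym^{p-2}$, and let $\rbar=\chi\oplus\chi'$, with $\chi\ne\chi'$ unramified. Lift $\chi$ to a crystalline character of weight $p-1$ at $\tilde\kappa_0$ and $0$ elsewhere. Lift $\chi'$ to one of weight $0$ at $\tilde\kappa_0$ and $1$ at the other $p-1$ embeddings. Their sum is a non-ordinary point of $R^\sigma$, and $|\Xi_\sigma|=2$.

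Breuil--M\'ezard cycles are pulled back from $\cX_{\red}$, so they give equal multiplicities to the three branches of $\cX_\sigma$. Hence none of these three special fibres is a linear combination of Breuil--M\'ezard cycles.
\end{rem}

\section{Counting automorphic lifts.}

\subsection{Patching}

\begin{para}\label{global}
We work in the setting of \cite[\S\S3--4]{GK}. Let $F/F^+$ be a CM extension which is unramified at all finite places and split above $p$, with $\zeta_p\notin F$. Choose a place $\tilde v$ of $F$ above each $v|p$ of $F^+$. Let $G$ be the totally definite unitary group of rank two which is quasi-split at all finite places.

Let $\bar\rho:G_F\to\GL_2(\F)$ be automorphic for $G$ and unramified away from $p$. Assume that $\bar\rho(G_{F(\zeta_p)})$ is adequate, and that the projective image of $\bar\rho$ is not $A_4$. Take a level $U$ as in \cite[\S4.1]{GK}. It is hyperspecial away from one auxiliary place, at which all lifts of $\bar\rho$ are unramified.

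Given Hodge types $\lambda$ and inertial types $\tau$ at the places $\tilde v$, let $S(\lambda,\tau)$ be the $\cO$-module of algebraic automorphic forms of level $U$ and type $(\lambda,\tau)$, localised at $\bar\rho$. Each Hecke eigensystem in $S(\lambda,\tau)\otimes\Qpbar$ has multiplicity two, because of the auxiliary place. If $Z=(Z_v)$ is a tuple of potentially crystalline components of type $(\lambda,\tau)$, then $N(Z)$ is the number of these eigensystems whose Galois representation lies on $Z_v$ at every $\tilde v$.
\end{para}

\begin{para}\label{patched}
We apply the construction of \cite[\S4.3]{GK}, imposing no condition at $p$ on the global deformation rings (as in \cite{CEGGPS}). We obtain power series rings $R_\infty$ over $\widehat\otimes_{v|p}R^\square_{\tilde v}$ and $S_\infty$ over $\cO$, and a single local homomorphism $S_\infty\to R_\infty$. Let $\mathfrak a$ be the augmentation ideal of $S_\infty$. Let $R_\infty(\lambda,\tau)$ be the potentially crystalline quotient of $R_\infty$. If nonzero, it has the same dimension as $S_\infty$, and has regular generic fibre.

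There are $R_\infty(\lambda,\tau)$-modules $M_\infty(\lambda,\tau)$ with the following properties \cite[\S\S4.3--4.4]{GK}.
\begin{enumerate}
\item $M_\infty(\lambda,\tau)$ is finite free over $S_\infty$, and $M_\infty(\lambda,\tau)/\mathfrak a\cong S(\lambda,\tau)$, compatibly with the local Galois representations.
\item $M_\infty(\lambda,\tau)[1/p]$ is locally free of rank two on a union of components of $\Spec R_\infty(\lambda,\tau)[1/p]$, and zero on the others. In the potentially Barsotti--Tate case its support is everything.
\item For a tuple $\sigma$ of Serre weights, write $M_\infty(\sigma)$ for the module of the corresponding crystalline type. Then $M_\infty(0,\tau)/\varpi$ is filtered by the modules $M_\infty(\sigma)/\varpi$, where $\sigma$ runs over the constituents of the reduction of $\sigma(\tau)$.
\end{enumerate}
For a tuple $Z$ of components, let $Z_\infty\subset\Spec R_\infty$ be the preimage of their product. After enlarging $E$, it is integral, and the cycle of its special fibre is the product of the $[\overline Z_v]$; cf.\ \cite[Lemma 3.3]{BLGHT}. Enlarging $E$ changes none of the degrees below.
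\end{para}

\subsection{Proof of the formula}

\begin{proof}[Proof of Theorem~\ref{C}]
For a tuple $Y$ of basic components, let $B_Y$ be the reduced special fibre of $Y_\infty$, which is irreducible by Theorem~\ref{B}. Let $n(Y)$ be its degree over $S_\infty/\varpi$ if it is finite over this ring, and let $n(Y)=0$ otherwise.

Suppose that $Z_\infty$ lies in the support of $M_\infty(\lambda,\tau)$. By (1) and (2), this holds in both cases of the theorem. We argue as in \cite[\S\S1.5, 2.2]{BBL}. The part of $M_\infty(\lambda,\tau)[1/p]$ supported on $Z_\infty$ is a direct summand, so it is projective over $S_\infty[1/p]$. Its rank at $\mathfrak a$ is $2N(Z)$, and its generic rank is twice the degree of $Z_\infty$ over $S_\infty$. So this degree is $N(Z)$.

The coordinate ring of $Z_\infty$ is finite and torsion free over $S_\infty$. It therefore becomes free over the discrete valuation ring $(S_\infty)_{(\varpi)}$, and its degree can be computed on the special fibre. By Theorem~\ref{B}, the cycle of that fibre is
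\[
\sum_Y\Big(\prod_{v|p}m_{Y_v}(Z_v)\Big)[B_Y].
\]
This proves the formula.

Now let each $Y_v$ be a component of $R^{\sigma_v}$, with $\sigma_v$ non-Steinberg. Choose $\tau_v$ as in Lemma~\ref{restrict}(1). By (2), $B_Y$ lies in the support of $M_\infty(0,\tau)/\varpi$. By (3), it then lies in the support of $M_\infty(\sigma')$ for some tuple $\sigma'$ of non-Steinberg weights. That support is a union of schemes $Y'_\infty$, with $Y'$ a tuple of basic components. By Theorem~\ref{B}, the only such scheme containing $B_Y$ is $Y_\infty$.

So $Y_\infty$ lies in the support, and the preceding argument applies with $Z=Y$. It shows that $B_Y$ is finite over $S_\infty/\varpi$, and that $N(Y)=n(Y)>0$.
\end{proof}

\begin{thebibliography}{CEGGPS}

\bibitem[BBL]{BBL} C.~Bao, J.~Bergdall and B.~Levin, \emph{On the distribution of modular points on deformation spaces}, arXiv:2612.50741.

\bibitem[BLGHT]{BLGHT} T.~Barnet-Lamb, D.~Geraghty, M.~Harris and R.~Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. Res. Inst. Math. Sci. 47 (2011).

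\bibitem[Bar20]{Bar1} R.~Bartlett, \emph{Irreducible components of some moduli spaces of crystalline Galois representations}, Forum Math. Sigma 8 (2020).

\bibitem[Bar23]{Bar2} R.~Bartlett, \emph{Potential diagonalisability of pseudo-Barsotti--Tate representations}, J. Th\'eor. Nombres Bordeaux 35 (2023).

\bibitem[Bre02]{Bre} C.~Breuil, \emph{Integral $p$-adic Hodge theory}, Algebraic geometry 2000, Azumino, Adv. Stud. Pure Math. 36 (2002).

\bibitem[CEGGPS]{CEGGPS} A.~Caraiani, M.~Emerton, T.~Gee, D.~Geraghty, V.~Pa\v{s}k\=unas and S.~W.~Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. 4 (2016).

\bibitem[CEGS]{CEGS} A.~Caraiani, M.~Emerton, T.~Gee and D.~Savitt, \emph{The geometric Breuil--M\'ezard conjecture for two-dimensional potentially Barsotti--Tate Galois representations}, Algebra Number Theory 19 (2025).

\bibitem[EG23]{EG} M.~Emerton and T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. 215 (2023).

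\bibitem[Gee06]{Gee} T.~Gee, \emph{A modularity lifting theorem for weight two Hilbert modular forms}, Math. Res. Lett. 13 (2006).

\bibitem[GK14]{GK} T.~Gee and M.~Kisin, \emph{The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations}, Forum Math. Pi 2 (2014). Section numbers refer to the arXiv version.

\bibitem[GLS15]{GLS} T.~Gee, T.~Liu and D.~Savitt, \emph{The weight part of Serre's conjecture for $\GL(2)$}, Forum Math. Pi 3 (2015).

\bibitem[Hel11]{Hel} E.~Hellmann, \emph{Connectedness of Kisin varieties for $\GL_2$}, Adv. Math. 228 (2011).

\bibitem[Ima10]{Imai} N.~Imai, \emph{On the connected components of moduli spaces of finite flat models}, Amer. J. Math. 132 (2010).

\bibitem[Kis06]{KisF} M.~Kisin, \emph{Crystalline representations and $F$-crystals}, Algebraic geometry and number theory, Progr. Math. 253 (2006).

\bibitem[Kis08]{KisPst} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

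\bibitem[Kis09a]{KisFF} M.~Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem[Kis09b]{Kis2} M.~Kisin, \emph{Modularity of $2$-adic Barsotti--Tate representations}, Invent. Math. 178 (2009).

\bibitem[PR09]{PR} G.~Pappas and M.~Rapoport, \emph{$\Phi$-modules and coefficient spaces}, Mosc. Math. J. 9 (2009).

\end{thebibliography}
\end{document}
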